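\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spe}{sp}

\title{Hodge filtrations and the denominators of period integrals}
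\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, away from finitely many primes, the exact exponential growth of the denominators of the integrals $\int g^n\omega$ on any smooth affine variety over $\QQ$. It is given by the relative position of two Hodge filtrations. For the Taylor coefficients of exponential periods, the Hodge numbers involved are the irregular ones.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Hodge numbers of a hypergeometric equation with exponents $\alpha_i,\beta_j$ are read off from the step function $\#\{j\mid\beta_j<x\}-\#\{i\mid\alpha_i\leq x\}$. This is due to Fedorov \cite{Fed} in the regular case. In the confluent case it is due to Sabbah and Yu \cite{SY}: one adds a linear term, and obtains the jumps of the irregular Hodge filtration initiated by Deligne \cite{Del}. Step functions of this form have an older use. By Legendre's formula, they give the $p$-adic valuations of the coefficients of hypergeometric series (see \cite{Chr}, and \cite{Rod,LY} for the link between the two facts).

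These coefficients satisfy a recurrence of order one. For other equations of geometric origin, regular or not, their place is taken by integrals $\int g^n\omega$, which satisfy recurrences of higher order. Such an integral is a linear form, with rational coefficients, in finitely many periods independent of $n$. The size of the denominators of these coefficients decides the outcome of many irrationality proofs, and sharp estimates have been sought family by family. Brown \cite[\S1]{Br26} points out that a general theorem is missing, and that the group used by Rhin and Viola to remove primes from the denominators lacks a geometric explanation (see also \cite[\S2]{Br14}). In this article we show that the equality between valuations and Hodge invariants holds for recurrences of any order, in any dimension.

Let $U$ be a smooth affine variety of dimension $d\geq1$ over $\QQ$, let $Y\subset U$ be a possibly empty simple normal crossing divisor, let $g,h$ be invertible functions on $U$, and let $q\geq1$ be an integer. We study the integrals $\int g^nh^s\omega$ over cycles relative to $Y$ and to the zeros of $g$, for $s\in\frac1q\ZZ$ and $\omega\in\Omega^d(U)$. The basic case is $h=q=1$, $s=0$.

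Choose a smooth projective compactification $X$ of $U$ such that $X\smallsetminus U$ and the closure of $Y$, still denoted by $Y$, form a simple normal crossing divisor $D=\sum D_j$. Write $\dv g=\sum\nu_jD_j$ and $\dv h=\sum\mu_jD_j$. For a real number $x\geq0$ and a divisor $A$ supported on $D$, we set
\begin{align*}
A_s(x)&=\lim_{y\to x,\ y>x}\fl{s\dv h-y\dv g}-Y,\\
K_s(A)&=\bigl(\Omega_X^\bullet(\log D)(A),\ \rd+s\dlog h\bigr).
\end{align*}
The $\QQ$-vector space $H_s=H^d(X,K_s(A_s(x)))$ does not depend on $x$ (Section \ref{sec:deg}), but the filtration
\[
F_x^iH_s=\text{image of }H^d\bigl(X,K_s(A_s(x))^{\geq i}\bigr)
\]
does. For $s=0$, the space $H_s$ is a relative de Rham cohomology group and $F_0$ is its usual Hodge filtration. Set $r=\dim H_s$ and choose a basis of $H_s$ adapted to both $F_x$ and $F_0$. For each basis vector, subtract its level in $F_0$ from its level in $F_x$. The resulting integers
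\[
e_1(s,x)\geq\cdots\geq e_r(s,x)
\]
form the \emph{relative position} of the two filtrations. They are step functions of $x$ with values in $[-d,d]$, and they vanish near $x=0$.

We fix an integer $N$, we set $R=\ZZ[1/N]$, and we make the following assumption. It holds as soon as $N$ is sufficiently divisible, because the divisors $A_s(x)$ lie in finitely many linear equivalence classes.

\begin{assumption}\label{ass}
The integer $N$ is a multiple of $2q\cdot d!$. The pair $(X,D)$ extends to a smooth projective $R$-scheme $X_R$ with a relative simple normal crossing divisor, which supports the divisors of $g$ and $h$. All the $R$-modules $H^b(X_R,\Omega^a(\log D)(A_s(x)))$ are free.
\end{assumption}

Suppose now that $s$ has exact denominator $q$, set $H=H_s$, and assume $r\geq1$. For a prime $p\nmid N$, let $s_p\in\frac1q\ZZ\cap[0,1)$ be defined by $ps_p\equiv s\bmod\ZZ$. The recurrences satisfied by the integrals are encoded in the Mellin transform (see \cite{LS})
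\[
\cH=H^d\bigl(U,(\Omega_U^\bullet(\log Y)(-Y)\otimes\QQ(\sigma),\ \rd+s\dlog h+\sigma\dlog g)\bigr).
\]
It is a quotient of $\Omega^d(U)\otimes\QQ(\sigma)$ of dimension $r$, and a difference module for the shift $S(c(\sigma)\omega)=c(\sigma+1)g\omega$. Each $\omega\in\Omega^d(U)$ defines a class $[g^n\omega]\in H$ for $n$ large. The coordinates of this class in a basis of $H$ are the rational coefficients mentioned above.

We measure denominators with respect to a fixed $R$-lattice $\Lambda\subset H$. If $M$ is another one, there is a basis $(b_k)$ of $\Lambda$ such that
\[
M=\bigoplus_{k=1}^r\den_k(M)^{-1}R\,b_k,
\]
for unique positive rational numbers $\den_k(M)$ prime to $N$ with $\den_k/\den_{k+1}\in\ZZ$. Thus $\den_1(M)$ is the common denominator of the coordinates of the vectors of $M$, divided by the common factor of their numerators. Likewise, for $w\in H$ nonzero, $\den(w)$ is the positive rational number prime to $N$ such that $\den(w)w$ is a primitive vector of $\Lambda$.

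\begin{theorem}
Let $\omega_1,\dots,\omega_l\in\Omega^d(U)$ span $\cH$. For $n$ large, the classes $[g^n\omega_i]$ generate an $R$-lattice $M_n\subset H$, with the following properties for $k=1,\dots,r$.
\begin{enumerate}[\rm(a)]
\item There is a nonzero polynomial $Q\in\ZZ[\sigma]$ such that, for any $T>0$, any $n\geq n_0(T)$ and any prime $p\geq n/T$ not dividing $Q(n)$,
\[
v_p\bigl(\den_k(M_n)\bigr)=e_k(s_p,n/p).
\]
\item With $s'$ running over the $\varphi(q)$ fractions of exact denominator $q$ in $[0,1)$, we have
\[
\lim_{n\to\infty}\frac{\log\den_k(M_n)}{n}=\delta_k:=\frac1{\varphi(q)}\sum_{s'}\int_0^\infty e_k(s',x)\,\frac{\rd x}{x^2}.
\]
\item Let $\omega\in\Omega^d(U)$ be such that $\omega,g^m\omega,\dots,g^{(r-1)m}\omega$ is a basis of $\cH$ for every $m\geq1$. Then $\frac1n\log\den([g^n\omega])$ tends to $\delta_1$ along a set of integers $n$ of density one.
\end{enumerate}
\end{theorem}

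Irregular Hodge numbers enter through the expansion
\[
\int e^{\tau(f-c)}\omega=\sum_{n\geq0}\frac{\tau^n}{n!}\int(f-c)^n\omega .
\]

\begin{corollary}
Let $f$ be a nonconstant function on a smooth irreducible affine variety $V$ of dimension $d$ over $\QQ$. Let $\rho_1\geq\dots\geq\rho_r$ be the jumps, with multiplicities, of the irregular Hodge filtration of $H^d_{\mathrm{dR}}(V,\rd+\rd f)$. For $c\in\QQ$ outside a finite set, take $U=V\smallsetminus f^{-1}(c)$, $g=f-c$, $Y=\varnothing$ and $s=0$. Then, with $\{x\}=x-\fl x$,
\[
\sum_{j\leq k}e_j(0,x)\leq\sum_{j\leq k}\bigl(\fl{\rho_j+\{x\}}-\fl{\rho_{r+1-j}}\bigr).
\]
If the difference module $\bigwedge^k\cH$ is irreducible, then
\[
\sum_{j\leq k}\bigl(\rho_j-\fl{\rho_{r+1-j}}\bigr)=\int_0^1\limsup_{m\in\ZZ,\ m\to\infty}\ \sum_{j\leq k}e_j(0,x+m)\ \rd x .
\]
\end{corollary}

\begin{remarks}\mbox{}
\begin{enumerate}[\rm(i)]
\item The theorem rests on an identity of lattices valid for all $n$ and all $p\nmid N$ (Proposition \ref{prop:frob}). For $r=1$, iterating this identity gives a formula of Legendre's type, which expresses the valuation as a sum of values of step functions at $n/p,n/p^2,\dots$.

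\item General upper bounds by powers of $\mathrm{lcm}(1,\dots,Cn)$ are known in various settings \cite{And,AKR,Ker}. Smaller denominators were found for hypergeometric integrals by Chudnovsky \cite{Chu}, Rukhadze \cite{Ruk}, Hata \cite{Hat}, and Rhin and Viola \cite{RV}, among others. Since (b) is an equality, it accounts for every saving of primes $p\nmid N$ which holds for a spanning set of forms, and it uses no symmetry of the integrals. The Hodge numbers of $F_x$ already force savings, and they are often given by Riemann--Roch (Sections \ref{sec:hodge} and \ref{sec:ex}). The convergence of the irrationality measures attached to such recurrences is the subject of \cite[Conj.\,2]{W}.

\item Assume that all exterior powers of $\cH$ are irreducible and that the Hodge symmetry $\rho_j+\rho_{r+1-j}=d$ holds. Then the corollary and (a) recover $\rho_j+\lceil\rho_j\rceil$, hence all the irregular Hodge numbers, from the denominators. The comparison of Hodge numbers used there (Lemma \ref{lem:irr}) is a variant of the stationary phase formula of \cite[\S5]{SY}, extended by Qin and Zhang \cite{QZ}.

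\item The $p$-adic input is Mazur's theorem \cite{Maz,BO,Og}, in the form given by the divided Frobenius of Fontaine and Messing \cite{FM}. We combine it with the logarithmic Cartier isomorphism with poles, as in \cite[Lem.\,3.3]{Har}. That Frobenius relates the exponents $\sigma$ and $p\sigma$ goes back to Dwork's Boyarsky principle \cite{Dw}. The point here is that a single Frobenius map describes the lattices for all $n$ at once, so that it drops out of their relative position.

\item We do not treat the finitely many primes dividing $N$. Nor do we prove (c) for all $n$; for Ap\'ery's approximations to $\zeta(3)$, a statement of that kind is posed as a problem in \cite[\S3.2]{RC}.
\end{enumerate}
\end{remarks}

\section{Logarithmic lattices and their Hodge filtrations}\label{sec:deg}

In this section $s\in\frac1q\ZZ$ is arbitrary. For $A=\sum a_jD_j$ and an element $\sigma$ of an $R$-algebra $R'$, we denote by $K_{s,\sigma}(A)$ the complex $\Omega^\bullet(\log D)(A)$ on $X_{R'}$ with differential $\nabla=\rd+s\dlog h+\sigma\dlog g$. Its \emph{residue} along $D_j$ is $s\mu_j+\sigma\nu_j-a_j$.

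\begin{lemma}\label{lem:res}
If this residue is invertible in $R'$, the inclusion $K_{s,\sigma}(A-D_j)\subset K_{s,\sigma}(A)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Take local coordinates adapted to $D$, with $D_j=\{t=0\}$, and let $\iota$ be the contraction with $t\partial_t$. By Cartan's formula, $\nabla\iota+\iota\nabla$ acts on the quotient complex as multiplication by the residue.
\end{proof}

We say that $A$ is \emph{$s$-admissible} if, for every $j$ such that $s\mu_j\in\ZZ$,
\[
s\mu_j-a_j\geq1\iff\nu_j>0\ \text{ or }\ D_j\subset Y .
\]
The divisors $A_s(x)$ are $s$-admissible, and so is the maximum of two $s$-admissible divisors. By Lemma~\ref{lem:res}, an inclusion between $s$-admissible divisors induces a quasi-isomorphism of the complexes $K_s$ over $\QQ$. The spaces $H^d(X,K_s(A))$, for $A$ admissible, are therefore canonically identified. This defines $H_s$.

\begin{lemma}\label{lem:deg}
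Let $\sigma$ be an indeterminate. For any $x\geq0$, the Hodge to de Rham spectral sequence of $K_{s,\sigma}(A_s(x))$ over $R[\sigma]$ degenerates at $E_1$.
\end{lemma}

\begin{proof}
For $y>x$ rational and close to $x$, we have $A_s(x)+Y=\fl{s\dv h-y\dv g}$. On the corresponding line bundle, the connection $\rd+s\dlog h-y\dlog g$ has finite monodromy. Its residues lie in $[0,1)$ and vanish along $Y$. By Hodge theory for cyclic covers \cite[Th.\,3.2]{EV}, the spectral sequence of the logarithmic de Rham complex of such a connection, twisted by $\cO(-Y)$, degenerates at $E_1$ over $\CC$. This is the assertion for the value $\sigma=-y$.

Over $R[\sigma]$, the term $E_1$ is free by Assumption \ref{ass}, and it specializes to the term $E_1$ at $\sigma=-y$. If the differentials $d_1,\dots,d_{k-1}$ vanish, then $d_k$ is a matrix of polynomials in $\sigma$ which vanishes at infinitely many points. Hence $d_k=0$.
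\end{proof}

It follows that the cohomology modules of $K_{s,\sigma}(A_s(x))$ and of its truncations are free, and commute with specialization of $\sigma$. Moreover, the truncations define a filtration by direct summands, and the specialized spectral sequences degenerate. At $\sigma=0$ we find that
\[
L_s(x):=H^d\bigl(X_R,K_s(A_s(x))\bigr)
\]
is an $R$-lattice in $H_s$, and that $F^iL_s(x):=H^d(X_R,K_s(A_s(x))^{\geq i})$ is equal to $L_s(x)\cap F^i_xH_s$. We also note that
\begin{equation}\label{eq:C}
A_s(x)=A_s(0)\quad\text{for }0\leq x<1/C,\qquad\text{where }C=q\max\bigl(1,\max\nolimits_j|\nu_j|\bigr).
\end{equation}

\section{Reduction from differential forms to logarithmic lattices}\label{sec:red}

Let $E$ be the sum of $A_s(0)$ and an effective divisor supported on $X\smallsetminus U$. We set
\[
\cL(E)=H^d\bigl(X_{R[\sigma]},K_{s,\sigma}(E)\bigr),\qquad\cL=\cL(A_s(0)).
\]
These are finitely generated $R[\sigma]$-modules, and $\cL$ is free of rank $r$ by Lemma \ref{lem:deg}. The residues met in passing from $A_s(0)$ to $E$ are nonzero polynomials in $\sigma$. This is clear if $\nu_j\neq0$, and they are negative constants if $\nu_j=0$. By Lemma \ref{lem:res}, and by passing to the limit over $E$, the maps $\cL\to\cL(E)\to\cH$ become isomorphisms over $\QQ(\sigma)$. In particular $\dim\cH=r$.

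Multiplication by $g^n$ identifies $K_{s,n}(E)$ with $K_s(E-n\dv g)$, and the divisor $E-n\dv g$ is $s$-admissible for $n$ large. We obtain $R$-linear maps
\[
\spe_n:\cL(E)\longrightarrow H_s,\qquad\spe_n(\sigma w)=n\spe_n(w),
\]
compatible with enlarging $E$. Since $A_s(0)-n\dv g=A_s(n)$, Lemma \ref{lem:deg} shows that $\spe_n$ maps $\cL$ onto $L_s(n)$. After clearing denominators, $\spe_n(w)$ is defined for any given $w\in\cH$ and all large $n$, and a basis of $\cH$ specializes to a basis of $H_s$. For $\omega\in\Omega^d(U)$ we have $\spe_n(\omega)=[g^n\omega]$, whence $\spe_n(Sw)=\spe_{n+1}(w)$.

\begin{lemma}\label{lem:forms}
Let $\omega_1,\dots,\omega_l$ span $\cH$ and let $M_n$ be the $R$-module generated by the $[g^n\omega_i]$. There is a nonzero $Q\in\ZZ[\sigma]$ such that, for $n$ large,
\[
Q(n)L_s(n)\subset M_n\quad\text{and}\quad Q(n)M_n\subset L_s(n).
\]
In particular $M_n$ is a lattice, and $|v_p(\den_kM_n)-v_p(\den_kL_s(n))|\leq v_p(Q(n))$ for all $p\nmid N$.
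\end{lemma}

\begin{proof}
After multiplying the $\omega_i$ by a nonzero integer, we can assume that they are sections of $\Omega^d(\log D)(E)$ on $X_R$, for some $E$ as above. The submodule of $\cL(E)$ that they generate and the image of $\cL$ both have a finitely generated torsion quotient. We choose $Q$ killing the two quotients, and we apply $\spe_n$. The last assertion holds because elementary divisors are monotone with respect to the inclusion of lattices.
\end{proof}

\section{Frobenius descent for logarithmic lattices}\label{sec:frob}

In this section we fix a prime $p\nmid N$, so that $p$ is odd and $p>d$. All lattices are tensored with $\ZZ_p$.

\begin{proposition}\label{prop:frob}
For every $s\in\frac1q\ZZ$ there is an isomorphism $\Phi:H_s\otimes\QQ_p\to H_{ps}\otimes\QQ_p$ such that, for all real $x\geq0$,
\begin{equation}\label{eq:frob}
L_{ps}(px)=\Phi\Bigl(\sum_{i=0}^dp^{-i}F^iL_s(x)\Bigr).
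\end{equation}
\end{proposition}

\begin{proof}
We replace $X_R$ with its $p$-adic completion. By properness, this does not change the cohomology of our complexes over $\ZZ_p$. Let $B$ be any divisor supported on $D$. We denote by $p^{d-\bullet}K_s(B)$ the subcomplex of $K_s(B)$ whose term of degree $j$ is $p^{d-j}\Omega^j(\log D)(B)$.

\smallskip
\emph{Step 1: the divided Frobenius.}
Cover $X$ by finitely many affine open sets $V_\alpha$ with \'etale coordinates $t_1,\dots,t_d$ such that each $D_j$ meeting $V_\alpha$ is defined by one of them. Let $\phi_\alpha$ be the lift of Frobenius given by $t_i\mapsto t_i^p$.

For a nonempty set $I$ of indices, set $V_I=\bigcap_{\alpha\in I}V_\alpha$. Let $\cP_I$ be the completed logarithmic divided power envelope of the diagonal in $\prod_{\alpha\in I}V_I$ (see \cite[\S\S5--6]{Kato}). For any $\alpha\in I$, it is the $p$-adically completed divided power polynomial algebra, over the structure sheaf of the factor $\alpha$, in the variables
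\[
u=\mathrm{pr}_\beta^*t_i/\mathrm{pr}_\alpha^*t_i-1\quad\text{or}\quad u=\mathrm{pr}_\beta^*t_i-\mathrm{pr}_\alpha^*t_i\qquad(\beta\in I\smallsetminus\{\alpha\}),
\]
according to whether or not $t_i$ defines a component of $D$. Let $\Omega_I^\bullet$ be its logarithmic de Rham complex. Let $\cJ$ be the divided power ideal generated by $p$ and the variables $u$, and let $\cJ^{[k]}$ be its divided powers, with $\cJ^{[k]}=\cP_I$ for $k\leq0$.

The product of the $\phi_\alpha$ induces an endomorphism $\phi$ of $\cP_I$, functorial in $I$. We have $\phi(u)\equiv u^p\equiv0\bmod p\cP_I$, and $v_p(p^m/m!)\geq\min(m,p-1)$ for all $m$. Hence
\begin{equation}\label{eq:div}
\phi(\cJ^{[k]})\subset p^k\cP_I\quad(0\leq k\leq d),\qquad\text{and also}\qquad\phi^*\Omega_I^j\subset p^j\Omega^j_I .
\end{equation}

For $w\in\cJ$, the series $(1+w)^s=\sum_ms(s-1)\cdots(s-m+1)w^{[m]}$ converges, since $s\in\ZZ_p$. The pullbacks of $\cO(B)$ by the various projections are the same fractional ideal of $\cP_I$. The units $(\mathrm{pr}_\beta^*h/\mathrm{pr}_\alpha^*h)^s$ identify the pullbacks of the connection $\rd+s\dlog h$, in a transitive way. This defines a line bundle with connection $\cE_I(B,s)$, functorial in $I$.

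Since $\phi_\alpha(h)/h^p\equiv1\bmod p$, we can define a morphism of complexes
\[
\phi^*:\cE_I(B,s)\otimes\Omega_I^\bullet\longrightarrow\cE_I(pB,ps)\otimes\Omega_I^\bullet
\]
as the pullback by $\phi$ followed, in the trivialization attached to $\alpha$, by multiplication by $(\phi_\alpha(h)/h^p)^s$. It does not depend on $\alpha$. By \eqref{eq:div}, its restriction to the subcomplex $\cJ^{[d-\bullet]}\cE_I(B,s)\otimes\Omega_I^\bullet$ is uniquely divisible by $p^d$.

Restriction to the diagonal gives quasi-isomorphisms
\[
\cE_I(pB,ps)\otimes\Omega_I^\bullet\to K_{ps}(pB)|_{V_I},\qquad
\cJ^{[d-\bullet]}\cE_I(B,s)\otimes\Omega_I^\bullet\to p^{d-\bullet}K_s(B)|_{V_I}.
\]
This is the filtered Poincar\'e lemma: the homotopy $u^{[m]}\rd u\mapsto u^{[m+1]}$ preserves the second complex. Taking \v Cech complexes, we obtain from $p^{-d}\phi^*$ a morphism in the derived category
\[
\psi_B:p^{d-\bullet}K_s(B)\longrightarrow K_{ps}(pB),
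\]
compatible with the inclusions of divisors $B$.

\smallskip
\emph{Step 2: $\psi_B$ is an isomorphism on hypercohomology.}
Identify the source of $\psi_B$ with the complex $(\Omega^\bullet(\log D)(B),p\nabla)$. On $V_\alpha$, by projecting the \v Cech complexes to their component $I=\{\alpha\}$, we see that $\psi_B$ is given in degree $j$ by $(\phi_\alpha(h)/h^p)^s\,p^{-j}\phi_\alpha^*$. Modulo $p$, the differential of the source is zero and that of the target is $\rd$. The induced map on cohomology sheaves is the inverse logarithmic Cartier operator tensored with $\cO(B)$, which is an isomorphism \cite[\S4.2]{DI}. Both complexes are $p$-torsion free and have finitely generated hypercohomology, so Nakayama's lemma gives the claim.

\smallskip
\emph{Step 3: the lattices.}
If $B$ is $s$-admissible, then $pB$ is $ps$-admissible, because $p\nmid q$. Thus $p^d\psi_B$ induces an isomorphism $\Phi:H_s\otimes\QQ_p\to H_{ps}\otimes\QQ_p$. By compatibility with inclusions, \emph{it does not depend on the admissible divisor $B$}.

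Now take $B=A_s(x)$ and $A=A_{ps}(px)$. Then $B=\fl{A/p}$, that is, $0\leq a_j-pb_j<p$ for all $j$. The residues $ps\mu_j-a$, for $pb_j<a\leq a_j$, are $p$-adic units. By Lemma \ref{lem:res}, we get $H^d(X,K_{ps}(pB))=L_{ps}(px)$.

It remains to show that the image of $H^d(X,p^{d-\bullet}K_s(B))$ in $H_s\otimes\QQ_p$ is $\sum_ip^{d-i}F^iL_s(x)$. Multiplication by $p^{d-i}$ maps $K_s(B)^{\geq i}$ to $(p^{d-\bullet}K_s(B))^{\geq i}$, which gives one inclusion. This map is an isomorphism in degree $i$, and $H^d(X,K_s(B)^{\geq i})\to H^{d-i}(X,\Omega^i(\log D)(B))$ is onto by Lemma~\ref{lem:deg}. So any class of $(p^{d-\bullet}K_s(B))^{\geq i}$ is the sum of a class coming from $p^{d-i}K_s(B)^{\geq i}$ and a class coming from $(p^{d-\bullet}K_s(B))^{\geq i+1}$. The other inclusion follows by descending induction on $i$.
\end{proof}

\section{End of the proof of the theorem}\label{sec:end}

We return to the number $s$ of the theorem. Changing $\Lambda$ affects finitely many primes, and changes all denominators by bounded factors. We can therefore take $\Lambda=L_s(0)$. For $p\nmid N$ we set
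\[
\varepsilon_k(p,n)=v_p\bigl(\den_kL_s(n)\bigr).
\]
Multiplication by a power of $h$ identifies the spaces, lattices and filtrations attached to two exponents which differ by an integer. Proposition \ref{prop:frob} thus describes the lattices of $H_s$ in terms of those of $H_{s_p}$. In particular, all the spaces $H_{s'}$ occurring in the theorem have dimension $r$.

\begin{lemma}\label{lem:local}
For all $p\nmid N$ and $n\geq1$ we have
\begin{equation}\label{eq:bound}
|\varepsilon_k(p,n)|\leq d\,\fl{\log(Cn)/\log p}.
\end{equation}
For any $T>0$, any sufficiently large prime $p$ and any $n\leq Tp$, we have
\begin{equation}\label{eq:exact}
\varepsilon_k(p,n)=e_k(s_p,n/p).
\end{equation}
\end{lemma}

\begin{proof}
We work over $\ZZ_p$ and write $\widetilde L_{s'}(x)=\sum_ip^{-i}F^iL_{s'}(x)$. Since $\Phi$ does not depend on $x$, the pair of lattices $(L_{ps'}(px),L_{ps'}(0))$ is isomorphic to the pair $(\widetilde L_{s'}(x),\widetilde L_{s'}(0))$.

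Let $m(x)$ be the least $m\geq0$ such that $p^mL_{s'}(0)\subset L_{s'}(x)\subset p^{-m}L_{s'}(0)$ for all $s'\in\frac1q\ZZ$. By \eqref{eq:C}, we have $m(px)=0$ if $Cx<1$. The inclusions $L\subset\widetilde L\subset p^{-d}L$ give $m(px)\leq m(x)+d$ for all $x$. Hence $m(x)\leq di$ whenever $Cx<p^{i+1}$ with $i\geq0$, which is \eqref{eq:bound}.

For $x\leq T$ and $s'\in\frac1q\ZZ\cap[0,1)$, only finitely many divisors $A_{s'}(x)$ occur. In each case choose a basis of $H_{s'}$ adapted to $F_x$ and $F_0$. For $p$ large, it is a $\ZZ_p$-basis of both $L_{s'}(x)$ and $L_{s'}(0)$. If a basis vector $b$ has level $i$ in $F_x$ and level $i'$ in $F_0$, it contributes the basis vectors $p^{-i}b$ to $\widetilde L_{s'}(x)$ and $p^{-i'}b$ to $\widetilde L_{s'}(0)$. This gives \eqref{eq:exact}.
\end{proof}

\paragraph{Proof of (a) and (b).}
Part (a) follows from \eqref{eq:exact} and Lemma \ref{lem:forms}. The same lemma gives
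\[
\log\den_k(M_n)=\sum_{p\nmid N}\varepsilon_k(p,n)\log p+O(\log n).
\]
Fix $T$. By \eqref{eq:bound}, the primes $p<n/T$ contribute at most $d\log(Cn)\pi(n/T)\sim dn/T$ in absolute value. For the other primes we use \eqref{eq:exact}. The class of $p$ in $(\ZZ/q)^\times$ corresponds bijectively to $s_p$, and $u\mapsto e_k(s',1/u)$ is a compactly supported step function on $[1/T,\infty)$. By the prime number theorem in arithmetic progressions, these primes contribute
\[
\frac n{\varphi(q)}\sum_{s'}\int_{1/T}^\infty e_k(s',1/u)\,\rd u+o(n)=\frac n{\varphi(q)}\sum_{s'}\int_0^Te_k(s',x)\frac{\rd x}{x^2}+o(n).
\]
Letting $T$ tend to infinity gives (b).

\paragraph{Proof of (c).}
Set $w_n=[g^n\omega]$. Let $Q_m$ be the polynomial given by Lemma \ref{lem:forms} for the forms $\omega,g^m\omega,\dots,g^{(r-1)m}\omega$. For $n$ large, $w_n$ is part of a basis of the lattice $M_n$ attached to $m=1$, so $v_p(\den w_n)$ lies between $v_p(\den_rM_n)$ and $v_p(\den_1M_n)$. By Lemma \ref{lem:forms} and \eqref{eq:bound},
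\[
|v_p(\den w_n)-\varepsilon_1(p,n)|\leq2d\,\fl{\log(Cn)/\log p}+v_p(Q_1(n)).
\]
We call $n$ \emph{exceptional for $p$} if the left-hand side is not zero. Fix $T$, let $Z$ be large and let $n\in[Z,2Z]$. Summing over $p$, we find
\begin{equation}\label{eq:defect}
|\log\den w_n-\log\den_1L_s(n)|\leq\frac{2dZ}T+o(Z)+2d\sum_p\log p,
\end{equation}
where the sum is over the primes $p\in(Z/T,2CZ]$ for which $n$ is exceptional.

We claim that, uniformly for $p$ in this range, only $o(Z)$ integers of $[Z,2Z]$ are exceptional. Let $\eta>0$. By Szemer\'edi's theorem \cite{Sz}, there is an integer $m_0$ such that any subset of density at least $\eta$ in a block of $m_0$ consecutive integers contains an arithmetic progression of length $r$, with difference $m\in[1,m_0]$. Cut $[Z,2Z]$ into such blocks. Discard the last incomplete block, the blocks containing a root of $Q_1\cdots Q_{m_0}$ modulo $p$, and the blocks on which $A_{s_p}(n/p)$ is not constant. Since $p>Z/T$, the number of discarded blocks is bounded independently of $Z$ and $p$ for $Z$ large.

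On a remaining block, the lattice $L=L_s(n)\otimes\ZZ_p$ is independent of $n$ by \eqref{eq:frob}, and so is $\varepsilon_1(p,n)$. By Lemma \ref{lem:forms}, $L$ contains all the $w_n$ of the block, and it is generated by $w_n,w_{n+m},\dots,w_{n+(r-1)m}$ for every progression in the block. One of these $r$ vectors must then attain the denominator $p^{\varepsilon_1(p,n)}$ of $L$. So the exceptional integers of the block contain no progression of length $r$, and their density is less than $\eta$. The claim follows.

Since $\sum_{p\leq2CZ}\log p=O(Z)$, the last term of \eqref{eq:defect} has mean $o(Z)$ over $n\in[Z,2Z]$. As $T$ is arbitrary, (b) shows that the mean of $|\frac1n\log\den w_n-\delta_1|$ over $[Z,2Z]$ tends to zero. This implies convergence along a set of density one.\qed

\section{Classical and irregular Hodge numbers}\label{sec:hodge}

We drop $s$ from the notation. Let $\lambda_1(x)\geq\dots\geq\lambda_r(x)$ be the levels of $F_x$. By Lemma \ref{lem:deg}, the level $i$ occurs with multiplicity
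\[
h^i(x)=\dim H^{d-i}\bigl(X,\Omega^i(\log D)(A(x))\bigr),
\]
which is $1$-periodic in $x$. Suppose that $Y=\varnothing$ and that all the $\nu_j$ are nonzero. For $y$ close to $x$, the local system in the proof of Lemma \ref{lem:deg} then has nontrivial monodromy around every $D_j$. Its cohomology on the affine variety $U$ equals its cohomology with compact support, and so is concentrated in degree $d$. In that case the Hodge numbers are given by Riemann--Roch:
\begin{equation}\label{eq:RR}
h^i(x)=(-1)^{d-i}\chi\bigl(X,\Omega^i(\log D)(A(x))\bigr).
\end{equation}

\begin{lemma}\label{lem:generic}
For all $x\geq0$ and $k\leq r$ we have
\begin{equation}\label{eq:ineq}
\sum_{j\leq k}e_j(x)\leq\sum_{j\leq k}\bigl(\lambda_j(x)-\lambda_{r+1-j}(0)\bigr),
\end{equation}
with equality for $k=r$. If $\bigwedge^k\cH$ is an irreducible difference module, then for every $x$ equality holds at $x+m$ for infinitely many integers $m\geq0$.
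\end{lemma}

\begin{proof}
The first assertion is clear in a basis adapted to $F_x$ and $F_0$. Consider the filtrations induced on $\bigwedge^kH$. Equality in \eqref{eq:ineq} means that the smallest nonzero step of $F_x$ is not contained in the largest proper step of $F_0$.

The truncations of $K_{s,\sigma}(A(x))$ define a filtration of $\cH$. Let $\cF$ be the smallest nonzero step of the induced filtration of $\bigwedge^k\cH$. By Lemma \ref{lem:deg}, for $m$ large, $\cF$ specializes under $\spe_m$ to the smallest nonzero step of $F_{x+m}$. By irreducibility, $\cF+S\cF+\dots+S^a\cF=\bigwedge^k\cH$ for some $a$. Hence, for all large $m$, the smallest nonzero steps of $F_{x+m},\dots,F_{x+m+a}$ span $\bigwedge^kH$. They cannot all lie in the largest proper step of $F_0$.
\end{proof}

We now consider the setting of the corollary. Choose a smooth projective compactification $X$ of $V$, with simple normal crossing boundary $D_\infty$, on which $f$ extends to a morphism to $\PP^1$. Let $P$ be the pole divisor of $f$. For all but finitely many $c$, the fibre $X_c$ is smooth and $D=D_\infty+X_c$ has simple normal crossings. We then have $H=H^d_{\mathrm{dR}}(V,f^{-1}(c))$, and $A(x)=\fl{xP}-X_c$ for $x\in[0,1)$. The choice of $X$ does not matter for the corollary, since the functions $e_k$ are determined by part (a) of the theorem.

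\begin{lemma}\label{lem:irr}
For $c$ outside a finite set, we have $\lambda_j(x)=\fl{\rho_j+\{x\}}$ for all $j$ and $x$.
\end{lemma}

\begin{proof}
We can assume that $x\in[0,1)$ is rational. Let $\Omega^i_f\subset\Omega^i(\log D_\infty)$ be the Kontsevich sheaf of forms $\omega$ such that $\rd f\wedge\omega$ is logarithmic. Near $P$ it is equal to $\dlog f\wedge\Omega^{i-1}(\log D_\infty)+\Omega^i(\log D_\infty)(-P)$. By \cite[Th.\,1.3.2 and Cor.\,1.4.5]{ESY}, we have
\begin{equation}\label{eq:ESY}
\dim H^{d-i}\bigl(X,\Omega_f^i(\fl{xP})\bigr)=\dim F_{\mathrm{irr}}^{i-x}/F_{\mathrm{irr}}^{i+1-x}=\#\{j\mid\fl{\rho_j+x}=i\}.
\end{equation}

Let $W$ be a Zariski neighbourhood of $\infty$ in $\PP^1$ over which the sheaves $\Omega^i_{X/\PP^1}(\log D_\infty)$ of relative logarithmic forms are locally free. On $X\times W$, consider the surjection from the pullback of $\Omega^i_X(\log D_\infty)$ to the direct image of $\Omega^i_{X/\PP^1}(\log D_\infty)$ by the graph of $f$. Both sheaves are flat over $W$. So is the kernel, and its formation commutes with restriction to fibres. Its fibre at $\infty$ is $\Omega_f^i$, and its fibre at $c\neq\infty$ is $\Omega^i(\log D)(-X_c)$.

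By semicontinuity, $h^i(x)$ is at most the number \eqref{eq:ESY} for $c$ outside a finite set. This set can be chosen independent of $x$, as only finitely many divisors $\fl{xP}$ occur. The sums over $i$ of the two sides are $\dim H^d(V,f^{-1}(c))$ and $\dim H^d_{\mathrm{dR}}(V,\rd+\rd f)$. These are equal for all but finitely many $c$ \cite[Th.\,1.1]{Sab}, so every inequality is an equality.
\end{proof}

The corollary follows from Lemmas \ref{lem:generic} and \ref{lem:irr}, and from the identity $\int_0^1\fl{\rho+x}\,\rd x=\rho$.

\section{Two examples}\label{sec:ex}

\paragraph{Linear forms in $1$ and $\log2$.}
Let $a,b,c$ be positive integers with $c'=a+b-c>0$. We take
\[
X=\PP^1,\quad D=\{0,1,-1,\infty\},\quad g=\frac{t^a(1-t)^b}{(1+t)^c},\quad\omega=\frac{\rd t}{1+t},
\]
with $Y=\varnothing$, $s=0$ and $N=2$. The space $H$ has the basis $\rd t,\omega$, whose integrals over $[0,1]$ are $1$ and $\log2$. The line $F_0^1$ is spanned by $\omega$. We have $\dim F^1_x=\kappa(x)+1$, where
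\[
\kappa(x)=\fl{cx}+\fl{c'x}-\fl{ax}-\fl{bx}\in\{-1,0,1\}.
\]
Thus $(e_1,e_2)=(1,0)$ if $\kappa=1$, and $(e_1,e_2)=(0,-1)$ if $\kappa=-1$.

If $\kappa=0$, then $F^1_x$ is spanned by $t^{\fl{ax}}(1-t)^{\fl{bx}}(1+t)^{-\fl{cx}}\omega$. Suppose that this class is equal to $\lambda\omega$. Taking residues at $-1$ shows that $\lambda$ is a coefficient of the polynomial $(u-1)^{\fl{ax}}(2-u)^{\fl{bx}}$, hence a nonzero integer. Integrating over $[0,1]$ gives $0<\lambda<1$, unless all the exponents vanish. So $(e_1,e_2)=(1,-1)$ apart from that trivial case. With $m=\max(c,c')$, we obtain
\[
\delta_1=m-\int_{x\geq1/m,\ \kappa(x)=-1}\frac{\rd x}{x^2}.
\]

The hypothesis of part (c) holds. Otherwise the ratio of $\int_0^1g^n\omega$ to the residue of $g^n\omega$ at $-1$, which is again a nonzero integer, would be eventually periodic in $n$. But this ratio is nonzero and tends to zero.

For $(a,b,c)=(6,8,7)$, the set where $\kappa=-1$ is, modulo $1$,
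\[
[\tfrac18,\tfrac17)\cup[\tfrac14,\tfrac27)\cup[\tfrac38,\tfrac37)\cup[\tfrac12,\tfrac47)\cup[\tfrac23,\tfrac57)\cup[\tfrac56,\tfrac67),
\]
and $\delta_1=5.542\ldots$. This is the upper bound behind Rukhadze's irrationality measure $3.891\ldots$ for $\log2$ \cite{Ruk}. The theorem shows that it is the true growth rate of the odd part of the denominators, along a set of integers of density one.

\paragraph{Linear forms in $1$ and $\zeta(2)$.}
The integrals of Rhin and Viola \cite{RV} correspond to
\[
g=t_1^{12}(1-t_1)^{12}\,t_2^{14}(1-t_2)^{14}\,(1-t_1t_2)^{-13}.
\]
Here $X$ is the blow-up of $\PP^1\times\PP^1$ at $(1,1)$, $(0,\infty)$ and $(\infty,0)$, with exceptional curves $E_1,E_2,E_3$. The divisor $D$ consists of the ten lines on $X$, and $r=2$. The function $g$ has zeros of orders $12,12,14,14,13$ along one anticanonical pentagon, and poles of orders $10,11,13,15,16$ along the other.

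We have $A(0)\sim K_X$ and $D\sim-2K_X$. Writing $A(x)=A(0)+G$, formula \eqref{eq:RR} gives
\[
h^2(x)=1+\tfrac12(G^2-G\cdot K_X),\qquad h^0(x)=1+\tfrac12(G^2+G\cdot K_X),\qquad h^1=2-h^0-h^2.
\]
The levels of $F_0$ are $2$ and $0$. By \eqref{eq:ineq}, the exponent $e_1(x)$ is at most $1$ when $h^2(x)=0$, and it is $0$ when $h^0(x)=2$.

For instance, let $x\in[\frac1{14},\frac1{13})$. Then $G$ is linearly equivalent to $E_1+E_3$ minus a fibre of $t_2$, so that $G^2=-2$ and $G\cdot K_X=0$. Both levels of $F_x$ are equal to $1$, and $(e_1,e_2)=(1,-1)$. Hence, for $n$ large, the primes $13n<p\leq14n$ not dividing $Q(n)$ occur in $\den_1(M_n)$ with exponent exactly one, instead of two. This saving is obtained from two intersection numbers, with no use of a permutation group.

\end{document}
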